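\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\sB}{\mathsf B}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1.}}

\title{A central limit theorem for the Poisson Lorentz gas at fixed density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

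\begin{abstract}
We consider a billiard particle moving among unit balls, allowed to overlap, whose centres form a Poisson process in $\R^d$. For every $d\ge2$ and every sufficiently small fixed intensity, we prove a functional central limit theorem for its position, with finite and non-zero variance. No Boltzmann--Grad limit is taken. The main tool is a quantitative local ergodic theorem for dispersing billiards with edges, which needs no bound on the complexity of the singularities.
\end{abstract}

\maketitle

\section{Introduction}

The stochastic behaviour of a measure preserving flow $(Y_t)$ is largely described by the limit laws of its Birkhoff sums $S_t\phi=\int_0^t\phi\circ Y_s\,ds$. In the Lorentz gas, a point particle moves at unit speed and is reflected by fixed convex obstacles. The first observable to consider is the velocity, whose Birkhoff sum is the displacement $X_t-X_0$. One expects a functional central limit theorem (FCLT): the process $(X_{ts}/\sqrt t)_{s\ge0}$ should converge to a Brownian motion.

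When the obstacles are periodic, the gas is a $\Z^d$-extension of a compact billiard. In the plane, with finite horizon, the FCLT is due to Bunimovich and Sinai \cite{BS}. Its local version \cite{SV} underlies the limit theorems of Dolgopyat, Sz\'asz and Varj\'u \cite{DSV} for integrable observables, and those of P\`ene and Thomine \cite{PT} for observables of zero integral. In higher dimension, the central limit theorem long depended on a hypothesis on the complexity of the singularities \cite{Ch,BT}. Canestrari, Chen and Liverani \cite{CCL} recently removed it for disjoint spheres in dimension three. Overlapping obstacles are harder, because their edges cut wave fronts without expanding them. They have been treated in the plane by De Simoi and T\'oth \cite{DST}. To our knowledge no unconditional central limit theorem covers them in higher dimension.

When the obstacles are random there is no compact quotient; see \cite{Le,CL,DL} for what is known about non-periodic gases. The classical model is that of balls centred on a Poisson process. A first step was the Boltzmann--Grad limit of Gallavotti, Spohn, and Boldrighini, Bunimovich and Sinai \cite{Ga,Sp,BBS}, in which the density vanishes and the number of collisions stays bounded. A second step was taken by Lutsko and T\'oth \cite{LT} (see also \cite{To25,MW}). In dimension three, they obtain a Brownian limit when the number of collisions grows at most like a certain power of the inverse density. They single out the FCLT at fixed density as the main open problem of the subject.

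In this paper we solve this problem at small density, in every dimension and in particular in $\R^3$. For a fixed small intensity, and a particle in the unbounded component of the vacant set,
\[
\left(\frac{X_{ts}-X_0}{\sqrt t}\right)_{s\ge0}\Longrightarrow(\sigma\mathcal B_s)_{s\ge0},\qquad 0<\sigma<\infty ,
\]
where $\mathcal B$ is a standard Brownian motion. The proof has two parts.

First, we construct random times at which the past and the future of the particle are independent. We use memories of random length, as is done for chains with infinite connections \cite{Be,CFF}, together with the convexity of the length of billiard paths, exploited in \cite{BFK}. By time reversal the resulting Markov chain is reversible, an idea found in \cite{To86} for persistent random walks. The theory of Kipnis and Varadhan \cite{KV,DFGW} then applies, provided that the jumps are square integrable.

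Second, we prove this integrability. One must exclude thin families of trajectories which travel far while constantly passing near edges. The local ergodic theorem of Sinai and Chernov \cite{SC,KSS,BCST} excludes exactly invariant families, because double singularities have codimension two. We prove a sharp form of this fact: the trajectories with two separate singular events at distance $\delta$ have measure at most $\delta^{2-\theta}$, for every $\theta>0$. We deduce a Sobolev inequality, by which a family of measure $v$ leaks at a rate of about $v^{2-1/(d-1)}$ or more. Any exponent smaller than $2$ is enough to conclude.

Section~\ref{sec:main} contains the setting and the statements. Sections~\ref{sec:double} and~\ref{sec:sobolev} are deterministic and give the two estimates just described. The regeneration times are built in Section~\ref{sec:regen}, their tails are bounded in Section~\ref{sec:tail}, and the FCLT is proved in Section~\ref{sec:end}.

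\section{Context and main results}\label{sec:main}

\subsection{The Poisson Lorentz gas}

Let $d\ge2$ and let $\omega$ be a Poisson process of intensity $\rho$ in $\R^d$, with expectation $\mathbb E$. Each $A\in\omega$ is the centre of a closed unit ball, also denoted by $A$. Put
\[
d_A(x)=|x-A|-1,\qquad n_A(x)=\frac{x-A}{|x-A|},\qquad V=\{x:\ d_A(x)>0\text{ for all }A\in\omega\}.
\]
For small $\rho$, the set $V$ has almost surely exactly one unbounded component $V_\infty$ \cite{MR}. The particle $X_t$ moves in $V$ at unit speed, with specular reflections.

Its $k$-th collision occurs at time $t_k$, at a point $q_k$ of a ball $A_k$, with normal $n_k$. The flight $k$ goes from $q_k$ to $q_{k+1}$ and has velocity $v_k$ and length $\tau_k$. The \emph{incidence} is $c_k=v_k\cdot n_k$, so that $v_k-v_{k-1}=2c_kn_k$. The sequence $(A_k)$ is the \emph{word} of the trajectory. The collision map preserves $\mu=c_0\,dq_0\,dv_0$, which is the usual measure on oriented lines. For translation invariant functions $f$ of the configuration and the trajectory, set
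\[
\bE f=\mathbb E\sum_{A\in\omega\cap[0,1)^d}\int_{\{A_0=A\}}f\,d\mu .
\]
The corresponding finite measure $\bP$ is invariant under the collision map and under time reversal. Hence almost every trajectory is defined for all times, and $t_k/k$ has a finite positive limit. We often use the mass transport principle: if indices send mass to one another by a shift invariant rule, then $0$ sends and receives the same mean mass. Every lattice of boxes used below has an independent uniform shift, regarded as part of the environment.

Constants $C$ depend only on $d$ and on an exponent $\theta$, while $C_\rho$ and $c_\rho$ may also depend on $\rho$. We have
\begin{equation}\label{eq:tau}
\bP(\tau_0<\delta)\le C_\rho\delta,\qquad \bP(\tau_0>t)\le C_\rho e^{-t/C_\rho}.
\end{equation}

\subsection{Results}

\begin{theorem}\label{thm:main}
For every $d\ge2$ there is $\rho_0>0$ such that, for every $\rho\in(0,\rho_0)$, the following holds for some $\sigma\in(0,\infty)$. Let $(\nu_\omega)$ be a measurable family of absolutely continuous probability measures on $V_\infty\times\mathbb S^{d-1}$. Then, for every bounded continuous function $\Phi$ on $C([0,\infty),\R^d)$,
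\[
\int\Phi\left(\Big(\frac{X_{ts}-X_0}{\sqrt t}\Big)_{s\ge0}\right)d\nu_\omega\longrightarrow E\big[\Phi(\sigma\mathcal B)\big]\qquad\text{as }t\to\infty,
\]
in probability with respect to $\omega$.
\end{theorem}

By stationarity, we obtain the annealed statement asked for in \cite{LT}.

\begin{corollary}\label{cor:annealed}
Let $\rho\in(0,\rho_0)$, and start the particle at the origin with a uniform velocity. Conditionally on $0\in V_\infty$, the process $(X_{ts}/\sqrt t)_{s\ge0}$ converges in distribution to $\sigma\mathcal B$.
\end{corollary}

The main step is a statement about the collision map.

\begin{theorem}\label{thm:cuts}
Let $\rho$ be small. Using auxiliary i.i.d.\ variables, one can define a stationary set of indices, called cuts, which is almost surely unbounded in both directions for trajectories in $V_\infty$ and has the following properties.
\begin{enumerate}
\item For almost every $\omega$, the pairs $(A_k,A_{k+1})$ at successive cuts form a reversible Markov chain.
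\item Let $b(n)$ be the $\bP$-measure of the event that $0$ is a cut and that the centres hit from $0$ to the next cut form a set of diameter at least $n$. Then $b(n)\le C_\rho n^{-\beta}$ for some $\beta>2$.
\end{enumerate}
\end{theorem}

\subsection{Geometric hypotheses}

The deterministic estimates concern finite configurations. The parameter $K$ is always large.

\begin{hypothesis}[$\mathrm R_K$]
There are at most $K$ balls. For every $x\in\R^d$, the vectors $n_A(x)$ such that $|d_A(x)|\le1/K$ are linearly independent, and the matrix that they form has least singular value at least $1/K$.
\end{hypothesis}

We say that the \emph{horizon} is at most $h$ in a region if each segment of length $h$ in it passes at distance less than $1/2$ from a centre. By discretization, the probability that this fails in a ball of radius $R\ge h\ge1$ is at most $C_\rho R^{2d}e^{-h/C_\rho}$. Where the horizon is at most $h$, a trajectory satisfies
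\begin{equation}\label{eq:bend}
\textstyle\sum c_k\ge1/(4h)\quad\text{over every time interval of length }h,
\end{equation}
since otherwise it would stay within $1/2$ of a segment of length $h$.

\begin{lemma}\label{lem:R}
The points of $\omega$ in a box of side $30T$ satisfy $(\mathrm R_{T^{d+1}})$ with probability tending to $1$ as $T\to\infty$. Under $(\mathrm R_K)$, a trajectory has at most $K^C$ collisions per unit time.
\end{lemma}

\begin{proof}
Fix $x$ and $j\le d+1$. The probability that $j$ spheres pass within $C/K$ of $x$, with least singular value at most $C/K$, is at most $C_\rho K^{-j}K^{-(d-j+1)}$. Summing over a grid of mesh $1/K$ gives $C_\rho T^d/K$, and the first claim follows.

For the second we use the theorem of Burago, Ferleger and Kononenko \cite{BFK} (see also \cite{AKP}), in the following form: if at most $d$ convex bodies of diameter at most $2$ contain a common ball of radius $r$, then a billiard trajectory outside them has at most $(C/r)^C$ collisions. Indeed their bound is polynomial in the non-degeneracy constant, which is here $O(1/r)$. Consider the balls within distance $1/(100dK^2)$ of $x\in V$. There is a vector $u$ with $|u|\le K\sqrt d$ and $u\cdot n_A(x)=1$ for all of them. They therefore contain the ball of radius $1/(4dK^2)$ centred at $x-u/(dK^2)$.
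\end{proof}

\section{Double singularities}\label{sec:double}

\subsection{Paths and strings}

A \emph{path} with word $A_1\cdots A_r$ is a polygonal line $q_0,\dots,q_{r+1}$ which obeys the reflection law at each $q_k\in\partial A_k$, with $c_k>0$. The other balls are ignored. A path is \emph{true} if it enters no ball.

A \emph{string} is a polygonal line $(q'_k)$ of minimal length, given its endpoints, under the constraints $q'_k\in A_k$. By convex duality, strings are characterized by the existence of vectors $v'_k$ and numbers $c'_k\ge0$ such that
\[
|v'_k|\le1,\qquad v'_k\cdot(q'_{k+1}-q'_k)=|q'_{k+1}-q'_k|=:\tau'_k,\qquad v'_k-v'_{k-1}=2c'_k(q'_k-A_k),
\]
with $c'_k=0$ unless $q'_k\in\partial A_k$. Thus paths are strings, and so are portions of strings.

Take a path $x(t)$ and a string $x'(t)$ with the same word, the string being parametrized affinely on each $[t_k,t_{k+1}]$. On this interval put $Q(t)=(v'_k-v_k)\cdot(x'(t)-x(t))$. With $\Delta_k=q'_k-q_k$, we have
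\begin{equation}\label{eq:Q}
\begin{gathered}
\frac{dQ}{dt}=\Big(1+\frac{\tau'_k}{\tau_k}\Big)(1-v_k\cdot v'_k)\ge\frac12\Big(1+\frac{\tau'_k}{\tau_k}\Big)|v'_k-v_k|^2,\\
Q(t_k+)-Q(t_k-)\ge2c_k|n_k\cdot\Delta_k|\ge c_k|\Delta_k|^2 .
\end{gathered}
\end{equation}
So $Q$ is non-decreasing. In particular, a path is the only string with its word and its endpoints.

\subsection{Distortion}

A line with direction $v$ has a \emph{contact} with the ball $A$ at the point $x$ in the two following cases.
\begin{itemize}
\item A \emph{near miss}: $x$ is the point of the line closest to $A$, and $d_A(x)>0$. The \emph{clearance} is $d_A(x)$, and we put $c=0$.
\item A \emph{hit}: $x\in\partial A$ and $c=|v\cdot n_A(x)|>0$. Let $u$ be the projection of $v$ on the tangent hyperplane. The clearance is $\min(c^2,e)$, where
\[
e=\inf\{\delta:\ |d_B(x+tu)|\le\delta\text{ for some ball }B\ne A\text{ and some }|t|\le\delta/c\}.
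\]
\end{itemize}
The two lines meeting at a reflection give it the same clearance. Suppose that a reflection has clearance larger than $s$, and that a point of an adjacent segment, at distance $\tau$ from it, is within $s/4$ of another sphere. Then
\begin{equation}\label{eq:ctau}
c^2>s\qquad\text{and}\qquad c\tau\ge s/4 .
\end{equation}
The \emph{interior contacts} of a path are its reflections and the near misses lying between two reflections. We call a path \emph{$s$-isolated} if it is true between its first and last reflections and all its interior contacts have clearance larger than $s$.

Paths with a given word are parametrized by their endpoints, taken in hyperplanes orthogonal to the end segments. We write $w$ for the density of $\mu$ in these coordinates.

\begin{lemma}\label{lem:dist}
Consider an $s$-isolated path with $r\le K$ reflections, such that $c_1\tau_0$ and $c_r\tau_r$ are at least $s/4$ (or $\tau_0\ge s/4$ if $r=0$). Move its endpoints by at most $\eps\le s/K^C$. Then there is a path with the same word and the new endpoints, and it is $s/2$-isolated. Each segment moves transversally by $O(\eps)$, and $v_k$ changes by $O(\eps/\tau_k)$. The numbers $c_k$, $\tau_k$, $w$, and the curvature at one end of the front issued from the other, are multiplied by $1+O(K^C\eps/s)$.
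\end{lemma}

\begin{proof}
Let the endpoints move at unit speed, and unfold the path along a line of direction $v=v_0$. The transversal displacement $J(t)\in v^\perp$ is piecewise affine. Its derivative jumps at $t_k$ by $R_kJ(t_k)$, where
\[
R_k=2c_kI+\frac2{c_k}\,a_k\otimes a_k
\]
and $a_k$ is the projection on $v^\perp$ of the unfolded normal. So $J$ minimizes the positive form
\begin{equation}\label{eq:form}
\mathcal Q(J)=\int|J'|^2+\sum_k\langle R_kJ(t_k),J(t_k)\rangle ,
\end{equation}
and the boundary value problem is non-degenerate. The function $|J|$ is convex, hence $|J|\le1$. It follows that $|\dot q_k|\le1/c_k$ and $|\dot v_k|\le2/\tau_k$. By \eqref{eq:ctau}, the logarithmic derivatives of $c_k$ and $\tau_k$ are $O(1/s)$.

Writing $v$ as the image of $v_k$ under $k$ reflections, we see that $v$ and $a_k$ move at speed $O(Kc_k/s)$, for each $k$. Moreover
\[
\frac{|a\cdot J|\,|\dot a\cdot J|}{c}\le\frac{|\dot a|}{c}\Big(\frac{(a\cdot J)^2}{c}+c|J|^2\Big).
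\]
Hence $\mathcal Q$, as a form in the values $J(t_k)$, has relative derivative $O(K/s)$. The curvature is a constrained minimum of $\mathcal Q$. Also $1/w=\prod_k\tau_k^{d-1}\det\mathcal Q_0$, where $\mathcal Q_0$ is the restriction of $\mathcal Q$ to fields vanishing at both ends. These estimates persist along the motion, and we integrate them.

Finally, each new segment is within $C\eps$ of the old one prolonged by $C\eps/c_k$ at its ends. The prolongations are within $C\eps$ of the tangent segments that define $e$. So a segment whose contacts have clearance larger than $s$ meets no new ball, and its clearances remain larger than $s/2$.
\end{proof}

\subsection{The estimate}

In the rest of this section we assume $(\mathrm R_K)$, and paths have at most $K$ reflections.

A \emph{piece} is a path, true between its first and last reflections, with a contact at each endpoint. Its two end segments may cross balls. It has \emph{level} $\delta$ if both end clearances are at most $\delta$. A path of length $\ell$ is \emph{$(\delta,\Lambda)$-rich} if, with $\varrho=\Lambda(\ell+\delta)$, either $\varrho\ge1/K$ or three spheres pass within distance $\varrho$ of it.

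Sets of pieces are measured by $\mu$, summing over words and end contacts. Since the dynamics is deterministic and preserves $\mu$, passing from a piece to a sub-piece is a measure preserving map of multiplicity at most $K^C$. Let $M(\delta,N,\Lambda)$ be the measure of the $(\delta,\Lambda)$-rich pieces of level $\delta$ with at most $N$ reflections. Trivially $M\le K^C$.

\begin{proposition}\label{prop:double}
For every $\theta\in(0,1/4)$, $\delta\in(0,1)$ and $\Lambda\ge1$,
\[
M(\delta,K,\Lambda)\le K^{C\log K}\Lambda^2\delta^{2-\theta}.
\]
\end{proposition}

We need two lemmas. Let $s\le K^{-2}$ and $\delta\le s/K^{C_0}$, with $C_0$ large. An end contact of an $s$-isolated path is \emph{sharp} if its clearance is at most $\delta$, if $c^2\notin(\delta,s]$, and if $(c+\tau)\tau\ge s/2$, where $\tau$ is the length of the end segment. The last condition is automatic when the path has a reflection, because the nearest reflection is at distance more than $s$ from the ball of the contact.

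\begin{lemma}\label{lem:escape}
\begin{enumerate}
\item The $s$-isolated $(\delta,\Lambda)$-rich pieces with at most $N$ reflections and two sharp ends have measure at most $K^C(\delta/s)^2M(s,N,10\Lambda)$.
\item Fix a point $y_0$ on a sphere, and measure paths issued from $y_0$ by solid angle. Take a family of $s$-isolated paths from $y_0$ with a sharp final contact. Its measure is at most $K^C\delta/s$ times that of the paths obtained from it by moving the final point by at most $s/K^C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\eps=s/K^{C_1}$, with $1\ll C_1\ll C_0$. The \emph{box} of a piece consists of the paths obtained by moving its endpoints $y_0,y_1$ transversally by at most $\eps$. Lemma~\ref{lem:dist} applies, and $w$ is nearly constant on the box. The direction $v$ of the last segment satisfies $|Dv|\le C/\tau$. There are two kinds of sharp contact with a ball $A$.

\emph{Tangential kind: $c^2\le\delta$.} Then $\tau^2\ge s/4$. Let $\varphi$ be the distance from the last line to the centre of $A$, minus $1$. A contact of this kind satisfies $|\varphi|\le\delta$. We have $d\varphi=n\cdot(dy_1+t\,dv)$, where $n$ is the normal at the closest point and $t$ is the signed distance from $y_1$ to that point. Here $|t|\le\sqrt\delta+C\eps+C\eps/\tau$, and $n$ varies by $O(\eps/s)$ on the box.

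\emph{Edge kind: $c^2>s$, and $e\le\delta$ because of a ball $B$.} Then $c\tau\ge s/4$. The hit point $x$ persists on the box and moves by $O(\eps/c)$. Put $\zeta=(v\cdot n_B)/(v\cdot n_A)$ at $x$, let $\zeta_0$ be its value at the centre of the box, and put $\varphi=d_B(x)/(1+|\zeta_0|)$. A contact of this kind satisfies $|\varphi|\le C\delta$, and
\[
(1+|\zeta_0|)\,d\varphi=(n_B-\zeta n_A)\cdot(dy_1+t\,dv),\qquad |t|\le C\eps/c .
\]
The vector $n_B-\zeta n_A$ is orthogonal to $v$. By $(\mathrm R_K)$ its norm is at least $(1+|\zeta|)/(2K)$. It varies by $O((1+|\zeta_0|)\eps/s)$ on the box.

In both cases, for a constant transversal vector $n_*$ with $|n_*|\ge1/(2K)$,
\[
d\varphi=n_*\cdot dy_1+O\big(\sqrt{\delta/s}+\eps/s\big)\,(|dy_0|+|dy_1|),
\]
and the error is much smaller than $1/K$. So, for fixed $y_0$, the condition $|\varphi|\le C\delta$ selects a proportion at most $K^C\delta/s$ of the values of $y_1$. The two end conditions have a diagonally dominant Jacobian, so together they select a proportion at most $K^C(\delta/s)^2$ of the box. Throughout the box, the end contacts persist with clearance at most $s$ and move by at most $\tau/10$. In case (1) the box therefore consists of $(s,10\Lambda)$-rich pieces of level $s$.

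Fix the word, the kinds of the ends and the balls involved. By Lemma~\ref{lem:dist}, two boxes which meet are contained in fixed dilates of each other and have comparable measures. Vitali's covering argument gives both assertions.
\end{proof}

\begin{lemma}\label{lem:two}
Consider a piece of level $\delta$ which is not $(\delta,10)$-rich. Take the squared incidences of its ends and reflections, and those clearances of its ends, reflections and near misses which are at most $\delta$. The non-zero numbers among these are covered by $20$ intervals of the form $[a,K^3a]$.
\end{lemma}

\begin{proof}
Only two balls $A$ and $B$ are within distance $\varrho<1/K$ of the piece. Near misses of these balls occur only on the end segments, so there are at most four. Discard them, as well as the ends and the first and last reflections. This removes at most $12$ numbers. If a reflection remains, the word alternates between $A$ and $B$. These balls overlap, since a gap narrower than $1/K$ contradicts $(\mathrm R_K)$.

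Let $q_k\in\partial A$ be a remaining reflection, and let $p_k=|q_k-B|^2-1$; the definition is symmetric for $q_k\in\partial B$. We have $q_k-B=n_{k+1}-\tau_kv_k=n_{k-1}+\tau_{k-1}v_{k-1}$. Hence
\[
p_k=\tau_k(\tau_k+2c_{k+1})=\tau_{k-1}(\tau_{k-1}+2c_{k-1}),
\]
and, on taking the scalar product with $v_{k-1}-v_k=-2c_kn_k$,
\begin{equation}\label{eq:concave}
c_{k-1}+c_{k+1}+\tau_{k-1}+\tau_k=c_k\big(|A-B|^2-2-p_k\big)\le2c_k .
\end{equation}
So $(c_k)$ is concave and positive, and the remaining $c_k$ agree up to a factor $K$. Next,
\[
\frac{c_{k+1}p_{k+1}}{c_kp_k}=\frac{1+\tau_k/(2c_k)}{1+\tau_k/(2c_{k+1})}.
\]
By \eqref{eq:concave}, the total variation of $\log(c_kp_k)$ over the remaining reflections is at most $\frac12\sum_k(2-c_{k-1}/c_k-c_{k+1}/c_k)$. This is at most $1$, because $a+1/a\ge2$. So the $p_k$, and the distances $d_B(q_k)$, agree up to a factor $CK$.

Finally \eqref{eq:concave} gives $|u\cdot(q_k-B)|\le c_k$ and $d_B(q_k)\le2c_k\tau_k$. By convexity of $d_B$, the contribution of $B$ to $e$ lies between $d_B(q_k)/2$ and $d_B(q_k)$. A third ball contributes at least $c_k\varrho/2\ge5c_k\tau_k$, so it plays no role. Two intervals therefore cover all the remaining numbers.
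\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:double}]
\step{A direct estimate}
Let $Z(s,\Lambda)$ be the measure of the lines containing an $(s,\Lambda)$-rich segment, of length $\ell\ge s/2$, on which $|d_A|\le4s$ for some ball $A$. On the middle half of this segment, $|v\cdot n_A|\le Cs/\ell$ by convexity. If $C\Lambda\ell<1/K$, then two other spheres are within distance $C\Lambda\ell$. By $(\mathrm R_K)$ and the coarea formula, the corresponding pairs $(x,v)$ have volume at most $K^Cs(\Lambda\ell)^2(s/\ell)$. If $C\Lambda\ell\ge1/K$, the same bound holds without using other spheres. Dividing by $\ell/2$ and summing over dyadic $\ell$, we get
\[
Z(s,\Lambda)\le K^C\Lambda^2s^2\log(2/s).
\]

\step{A recursion}
Let $0=a_0<a_1<\dots<a_{81}$ be constants with $a_{j+1}-a_j\ge C_0+3$. Put $\delta_j=\delta K^{a_j}$ and $\delta^*=\delta_{81}$. We may assume $\delta^*\le K^{-2}$, since otherwise the trivial bound suffices. We claim that
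\begin{equation}\label{eq:rec}
M(\delta,N,\Lambda)\le K^C\Big(M(\delta^*,\lfloor N/2\rfloor,100\Lambda)+Z(\delta^*,100\Lambda)+\sum_{j<81}\frac{\delta_j^2}{\delta_{j+1}^2}M(\delta_{j+1},N,100\Lambda)\Big),
\end{equation}
where the first term is absent if $N=0$, and $C$ does not depend on the $a_j$.

Take a piece counted on the left, of length $\ell$. If $\ell\le\delta^*$, its first line is counted by $Z$. Otherwise, mark its ends and its interior contacts of clearance at most $\delta^*$. The marks up to the middle reflection, inclusive, span a first \emph{collar}, and the other marks span a second one. A collar may be a single point, and both are if there is no reflection. A collar which is not a point is a piece of level $\delta^*$ with at most $\lfloor N/2\rfloor$ reflections. If it is $(\delta^*,100\Lambda)$-rich, it is counted by the first term.

Suppose that neither collar is rich in this sense. Then each has length at most $\ell/10$, because the whole piece is rich. By Lemma~\ref{lem:two}, there is $j<81$ such that no clearance and no squared incidence in the collars lies in $(\delta_j,\delta_{j+1}]$. In each collar take the innermost mark of clearance at most $\delta_j$. These two marks bound a $\delta_{j+1}$-isolated piece of length at least $0.8\,\ell$, which is $(\delta_j,10\Lambda)$-rich. If both its ends are sharp, Lemma~\ref{lem:escape} gives the last term. If not, it is a segment with $(c+\tau)\tau<\delta_{j+1}$ at one end, and it is counted by $Z$. This proves \eqref{eq:rec}.

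\step{Conclusion}
Fix $\delta_{\min}>0$. Let $M^*(N)$ be the supremum of $M(\delta,N,\Lambda)\Lambda^{-2}\delta^{\theta-2}$ over $\delta\ge\delta_{\min}$ and $\Lambda\ge1$; it is finite. Choose the $a_j$ so that $\theta a_{j+1}\ge2a_j+C+1$. The last sum in \eqref{eq:rec} then contributes at most $M^*(N)/2$. Hence $M^*(N)\le K^C(M^*(\lfloor N/2\rfloor)+1)$ for $N\ge1$, and $M^*(0)\le K^C$, uniformly in $\delta_{\min}$.
\end{proof}

\section{A quantitative local ergodic theorem}\label{sec:sobolev}

Assume $(\mathrm R_K)$. Let $a\in[1/K,1]$, and take an oriented hyperplane through a point at distance at least $8a$ from every ball. A flight crossing it near that point has coordinates $z=(y,p)\in\R^D$, where $D=2d-2$, $y$ is the crossing point and $p$ is the tangential velocity. In these coordinates $\mu$ is Lebesgue measure. We call $\cU=\{|z|<a/10\}$ a \emph{chart} of size $a$, and put $\cU'=\{|z|<a/2\}$.

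Suppose given a rule which stops the future word $A_1A_2\cdots$, the decision depending only on the letters already read, and a similar rule for the past word $A_0A_{-1}\cdots$. They define two half-trajectories, going from the hyperplane to a collision. We assume that, for almost every $z\in\cU'$, each half has at most $K/2$ collisions and length at most $K$, and that the incidences of its intermediate collisions add up to at least $1/K$.

\begin{proposition}\label{prop:sob}
Let $g^-$ and $g^+$ be functions of the stopped past word and of the stopped future word respectively, with values in $[0,1]$. Put $\psi=|g^+-g^-|$ and $\cE=\int_{\cU'}\psi^2d\mu$, and let $g_0$ be a median of $g^-$ on $\cU$. Then, for $\theta\in(0,1/4)$ and $t,\eta_*\in(0,1)$,
\[
\mu\{z\in\cU:\ |g^-(z)-g_0|>t\}\le K^{C\log K}\Big(\big(\eta_*^{-2\theta}t^{-2}\cE\big)^\gamma+\eta_*^{1/2}\Big),\qquad \gamma=\frac D{2D-2}>\frac12 .
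\]
\end{proposition}

Let $\delta^\pm(z)$ be the least clearance of the collisions and near misses of each half. Let $\mathcal X_s$ be the set of $z\in\cU'$ for which two such contacts, of clearance at most $s$, bound an $(s,10)$-rich piece. Write $K'$ for quantities of the form $K^{C\log K}$. By Proposition~\ref{prop:double}, and directly from $(\mathrm R_K)$,
\begin{equation}\label{eq:X}
\mu(\mathcal X_s)\le K's^{2-\theta},\qquad \mu\{\min(\delta^-,\delta^+)\le s\}\le K^C\sqrt s .
\end{equation}
If $s<a$ and $z\notin\mathcal X_s$, then $\max(\delta^-(z),\delta^+(z))>s$, because a piece joining the two halves is longer than $1/K$.

The \emph{past front} of $z$ is the set of flights whose past half has the same word and the same starting point as that of $z$. Future fronts are defined in the same way. The function $g^-$ is constant on past fronts, and $g^+$ on future fronts.

\begin{lemma}\label{lem:front}
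There is $L=K^C$ such that the following holds for $s\le1/L$, at points with $|z|<a/4$, and also with past and future exchanged.
\begin{enumerate}
\item If $\delta^-(z)>s$, the past front of $z$ contains a graph $p=\nabla\ell^-(y)$ over the ball of radius $s/L$ around $y(z)$. On it, $\delta^->s/2$, the Hessian of $\ell^-$ lies between $1/L$ and $L$ and is $(L/s)$-Lipschitz, and the conditional density of $\mu$ varies by at most a factor $2$.
\item Let moreover $R\le s/(2L)$. On this graph, above the ball of radius $R$, the points outside $\mathcal X_s$ with $\delta^+\le R/L$ form a proportion at most $1/100$.
\item Let $\eta\le L^{-2}$. If $|z-z'|\le\eta$ and $\delta^-(z),\delta^+(z')>L\eta$, then the past front of $z$ meets the future front of $z'$ at a point $[z,z']$ within $L\eta$ of $z$. The image of $\mu\otimes\mu$ on such pairs under this map is at most $L\eta^D\mu$.
\end{enumerate}
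\end{lemma}

\begin{proof}
(1) Here $\ell^-$ is the length of the past half. Apply Lemma~\ref{lem:dist}, whose proof shows that the end segments also remain true. The Hessian is at most $C/a$, because the last segment is longer than $a$. It is at least $1/(CK)$ by \eqref{eq:form} and our assumption on the incidences.

(2) Put $\delta_j=(R/L)K^{C_2j}$ for $j\le41$, and take $L\ge K^{41C_2}$. At a point outside $\mathcal X_s$, the contacts of clearance at most $s$ span a piece which is not rich, or reduce to one. By Lemma~\ref{lem:two}, some interval $(\delta_j,\delta_{j+1}]$ contains none of their clearances and squared incidences. Stop at the first future contact of clearance at most $\delta_j$. The path from the starting point of the front to this contact is $\delta_{j+1}$-isolated and has a sharp end. By Lemma~\ref{lem:escape}(2), such points have measure at most $K^{C-C_2}$ times that of the graph above the ball of radius $2R$. Choose $C_2$ large.

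(3) The future front is a graph $p=-\nabla\ell^+(y)$. The function $\ell^-+\ell^+$ is uniformly convex and has gradient $O(K\eta)$ at $y(z)$. It therefore has a critical point within distance $K^C\eta$. For given words, let $q_\pm$ be the far endpoints and $w^\pm=|\det\partial_{q_\pm}\partial_y\ell^\pm|$. Then
\[
\mu=w^-\,dq_-\,dy=w^+\,dq_+\,dy=\frac{w^-w^+}{\det\partial_y^2(\ell^-+\ell^+)}\,dq_-\,dq_+ .
\]
The factors $w^\pm$ are nearly constant in $y$ at the scale considered. Integrating the first two expressions over $y$ in a ball of radius $\eta$ and comparing with the third gives the bound.
\end{proof}

For $x\in\cU$, call the ball $B(x,\eta)$ \emph{good} if $\eta\le L^{-C_3}$ and
\[
\mu(\mathcal X_{L^2\eta}\cap B^*)\le L^{-C_3}\eta^D,\qquad\text{where }B^*=B(x,L^2\eta),
\]
the constant $C_3$ being large.

\begin{lemma}\label{lem:good}
For each good ball there is a number $g_B$ such that $|g^--g_B|$ is at most $L^C$ times the mean of $\psi$ on $B^*$, except on a proportion $100^{-D}$ of the ball.
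\end{lemma}

\begin{proof}
Put $s=L^2\eta$, $R=\eta/L^8$ and $r=R/(4L^2)$. A point $z\notin\mathcal X_s$ has a \emph{long} front: the past one if $\delta^-(z)>s$, the future one otherwise. Call $z$ \emph{mobile} if moreover $\mathcal X_s$ fills at most $1/10$ of this front above each of the balls of radii $R$ and $\eta$. By Lemma~\ref{lem:front}(1) and Fubini's theorem, the non-mobile points of $B(x,10L\eta)$ have measure at most $C\mu(\mathcal X_s\cap B^*)$. By Lemma~\ref{lem:front}(2), applied with radius $\eta$, the set of points of $B(x,2L\eta)$ with $\min(\delta^-,\delta^+)>\eta/L$ has measure at least $\eta^D/C$. Choose a target $z_*$ uniformly in this set, and a point $z$ uniformly in $B(x,\eta)$.

We steer $z$ towards $z_*$. Suppose that $z$ is mobile, and let $\nu$ be the unit vector pointing to $z_*$. Above one half of the ball of radius $R$, the tangent plane to the long front satisfies $\nu\cdot(\,\cdot-z)\ge0$. The front is within $LR^2/s\le r/10$ of this plane. Choose $z_1$ uniformly among the points of the front above this half ball for which $\min(\delta^-,\delta^+)>R/L$. They make up at least a quarter of the whole ball, by Lemma~\ref{lem:front}(2). Then choose $z_2$ uniformly in $B(z_1+r\nu,r/2)$. We have
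\[
\nu\cdot(z_2-z)\ge r/4,\qquad |z_2-z|\le2LR .
\]
So the distance to $z_*$ decreases by at least $r/8$, as long as it exceeds $64\eta/L^4$. We replace $z$ by $z_2$ and repeat. After at most $L^{12}$ steps, the current point is within $64\eta/L^4$ of $z_*$.

Conditionally on $z_*$, each point visited has density at most $Cr^{-D}$. If $C_3$ is large, then with probability as close to $1$ as we wish the initial point and all the points $z_2$ are mobile. In that case Lemma~\ref{lem:front}(3) joins each $z_1$ to the following $z_2$, and the last point to $z_*$. Thus $|g^-(z)-g^-(z_*)|$, for the initial $z$, is at most a constant times the sum of $\psi$ over the points visited and the intersection points. All these lie in $B^*$ and have density at most $L^C\eta^{-D}$. Markov's inequality and Fubini's theorem give a value of $z_*$ for which $g_B=g^-(z_*)$ is suitable.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sob}]
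We may assume that $\eta_*$ is dyadic and smaller than $L^{-C_3}$. For dyadic $\eta\le1$, call $x\in\cU$ \emph{$\eta$-bad} if $B(x,\eta)$ is not good. Let $N_\eta$ be the $\eta$-neighbourhood of the set of $\eta$-bad points. By \eqref{eq:X}, $\mu(N_\eta)\le K'\eta^{2-\theta}$. Hence
\[
\Theta=\sum_{\eta\ge\eta_*}\eta^{-1}\mathbf 1_{N_\eta}\qquad\text{satisfies}\qquad \|\Theta\|_2\le K'\eta_*^{-\theta/2}.
\]
Let $\cM\psi$ be the Hardy--Littlewood maximal function of $\psi\mathbf 1_{\cU'}$, and let $\Xi=L^{C_4}\log(1/\eta_*)$ with $C_4$ large. Call $z$ \emph{tame} if $\Xi\,\cM\psi(z)\le t/10$ and if $|g^--g^-(z)|\le t/10$ on at least half of $B(z,\eta_*/16)$. By the maximal theorem, Lemma~\ref{lem:front}(3) and \eqref{eq:X}, the other points have measure at most $K^C(\eta_*^{-2\theta}t^{-2}\cE+\eta_*^{1/2})$.

\step{Chaining along a segment}
Let $z,z'\in\cU$ be tame, and suppose that the segment between them contains no $\eta$-bad point with $\eta<\eta_*$. Declare $z$ and $z'$ to be $\eta_*$-bad as well. For $x$ on the segment, put
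\[
\varrho(x)=\tfrac1{10}\inf\{\eta'+|x-x'|:\ x'\text{ is an }\eta'\text{-bad point of the segment}\},
\]
and let $\eta(x)$ be the dyadic number in $(\varrho(x)/2,\varrho(x)]$. Then $B(x,\eta(x))$ is good, and $\eta(z)=\eta(z')=\eta_*/16$. Join $z$ to $z'$ by points $x_i$ at successive distances $\eta(x_i)/2$, the last one possibly smaller. Consecutive balls overlap enough for Lemma~\ref{lem:good} to compare their values $g_B$.

Attach to each $x_i$ an $\eta'$-bad point $x'$ with $\eta'+|x_i-x'|\le30\eta(x_i)$. The mean of $\psi$ on the enlarged ball of $x_i$ is at most $C\cM\psi$ at every point of $B(x',\eta')$. For given $\eta'$, at most $C\log(1/\eta_*)$ of the $x_i$ are attached to the points of an interval of length $\eta'$. Summing, and using that $z$ and $z'$ are tame, we obtain
\begin{equation}\label{eq:chain}
|g^-(z)-g^-(z')|\le\frac t2+\Xi\int_{\text{line }zz'}\Theta\,\cM\psi .
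\end{equation}

\step{Averaging}
Let $v$ be the measure of the set of tame points with $g^->g_0+t$, and choose $z$ uniformly in this set. Choose $z'$ uniformly among the tame points with $g^-\le g_0$. We may assume that these fill a quarter of $\cU$, since otherwise there is nothing to prove. For $\varphi\ge0$ supported in a ball of radius $2$, polar coordinates around $z$ give
\[
E\int_{\text{line }zz'}\varphi\le K^C\,E\int\varphi(y)|y-z|^{1-D}dy\le K^Cv^{1/D-1}\int\varphi .
\]
Take $\varphi=\sum_{\eta<\eta_*}\eta^{-1}\mathbf 1_{N_\eta}$. This shows that either $v\le K'\eta_*^{1/2}$, or \eqref{eq:chain} holds with probability at least $1/2$. In the second case, take $\varphi=\Theta\,\cM\psi$. By the Cauchy--Schwarz inequality,
\[
t\le K^C\,\Xi\,v^{1/D-1}\|\Theta\|_2\,\cE^{1/2},\qquad\text{so that}\qquad v^{2-2/D}\le K'\eta_*^{-2\theta}t^{-2}\cE .
\]
The set $\{g^-<g_0-t\}$ is treated in the same way.
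\end{proof}

\section{Regeneration times}\label{sec:regen}

\subsection{Contraction}

In this section a word $u=A_i\cdots A_j$ includes the two balls containing the endpoints. Its \emph{length} is the least length of a string with this word. It differs by at most $4$ from the length of any path with this word.

Let $\lambda(u)$ be the largest number such that, for every true path and every string with word $u$,
\[
Q(t_j-)\ge e^{\lambda(u)}Q(t_i+)\ \text{ if }Q(t_i+)>0,\qquad Q(t_i+)\le e^{\lambda(u)}Q(t_j-)\ \text{ if }Q(t_j-)<0 .
\]
It increases when $u$ is extended, is superadditive, and is invariant under reversal. It is finite if $u$ has a true path. Note that $|Q|\le4$.

\begin{lemma}\label{lem:lambda}
If $u$ has length $t$ and lies in a region with horizon at most $h$, where $h\ge1$, then $\lambda(u)\ge\lfloor t/h\rfloor/C$. If $u$ has three letters, and all its true paths have flights longer than $S$ and incidence at least $1/2$, then $\lambda(u)\ge\frac12\log S$.
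\end{lemma}

\begin{proof}
Let $I$ be the increase of $Q$ over a time interval of length $h$. It suffices to prove that $\inf|Q|\le CI$ on this interval. Let $J$ be the component of $x'-x$ orthogonal to the velocity. By \eqref{eq:Q} and \eqref{eq:bend}, $\inf|J|^2\le4hI$. By minimality, the string has length at most $h+4$ on the interval. So the total variation of $J$ along the flights is at most $\sqrt{2(h+4)I}$. At a collision, $|J|^2$ jumps by at most $8c_k|n_k\cdot\Delta_k|$, and these numbers add up to at most $4I$. Therefore $\sup|J|^2\le ChI$. At some time $1-v\cdot v'\le I/h$, and then
\[
|Q|\le|v'-v|\,|J|+2(1-v\cdot v')\le CI .
\]
For the second claim, the increase of $Q$ is at least $\frac12S|v'_{k-1}-v_{k-1}|^2+\frac12|\Delta_k|^2\ge\sqrt S\,|Q(t_k-)|$, where $k$ is the middle letter.
\end{proof}

\subsection{Windows and the Markov property}

For $m\ge1$ we define the \emph{window} $W_j(m)$ of the flight $j$. Starting from $A_{j+1}$, take the shortest block of the word with $\lambda\ge m$, and then, starting from its last letter, a second such block. Do the same to the left of $A_j$. The window is the union of these four blocks, and the \emph{inner window} is the union of the two nearest ones. Windows increase with $m$, and each is determined by the letters that it contains.

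Let a front travel along a path, with curvature $\mathcal K\ge0$ just after the collision $j$. During the flight $j$, its density is multiplied by $f^+=\det(I+\tau_j\mathcal K)^{-1}$. For the front issued from the first point, the product of these factors along the path is $w$, the first factor being read as $\tau^{1-d}$. The same holds for the factors $f^-$ of the reversed path. So $w$ is also the product of the symmetric factors $\sqrt{f^+f^-}$.

Say that $W_j(m)$ \emph{certifies} the flight $j$ if, in every string with this word, the segment $j$ has positive length, satisfies $c'_j,c'_{j+1}>0$, and meets no ball other than $A_j$ and $A_{j+1}$. In that case, let $f_j(m)$ be the infimum of $\sqrt{f^+f^-}$ over all true paths with this word, and over all fronts of non-negative curvature (possibly infinite) entering at its two ends. Put $f_j(m)=0$ if the flight is not certified, if there is no true path, or if $m=0$. Along a trajectory, $f_j(m)$ increases to a limit $f_j$.

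\begin{lemma}\label{lem:local}
There is $\alpha_0=\alpha_0(d)>0$ such that the following holds for large $m$. Suppose that, in $W_j(m)$, a trajectory has at most $e^{\alpha_0m}$ collisions, flights shorter than $e^{\alpha_0m}$, and clearances larger than $e^{-4\alpha_0m}$. Then the flight $j$ is certified, and all the values in the infimum defining $f_j(m)$ agree up to a factor $1+e^{-\alpha_0m}$.
\end{lemma}

\begin{proof}
Compare the trajectory with a string having the word $W_j(m)$. Because of the two outer blocks, $|Q|\le4e^{-m}$ on the inner window. By \eqref{eq:Q} and \eqref{eq:ctau}, the points and velocities of the string are within $e^{-m/3}$ of those of the trajectory there, if $\alpha_0$ is small. This certifies the flight.

Let $i$ be the first index of the inner window. For the front issued from $q_i$, the factor $f^+$ is a ratio of two densities $w$. By Lemma~\ref{lem:dist}, it is the same for all true paths with the word $W_j(m)$, up to a factor $1+O(e^{-m/4})$.

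It remains to change the front along one such path. Take two Jacobi fields, belonging to two fronts of non-negative curvature at $t_i$, and equal to the same unit vector at $t_{j+1}$. They have norm at most $1$ on $[t_i,t_{j+1}]$. Their difference $Y$ satisfies $Y\cdot Y'\ge-8/\tau_i$ at time $t_i+$, and $Y\cdot Y'=-|Y(t_j)|^2/\tau_j$ at time $t_j+$. The definition of $\lambda$, applied to infinitesimally close paths, gives $|Y(t_j)|^2\le8e^{-m}\tau_j/\tau_i$. So the two matrices $(I+\tau_j\mathcal K)^{-1}$ differ by $O(e^{-m/3})$. Their eigenvalues are at least $e^{-C\alpha_0m}$, since $\mathcal K\le2/c_j+1/\tau_{j-1}$. Their determinants therefore agree to the required precision. The same argument applies to $f^-$.
\end{proof}

Let $(U_j)$ be i.i.d.\ uniform variables on $[0,1]$; we keep the notation $\mu$ and $\bP$ for the extended measures. Put
\[
m_j=\min\{m:\ f_j(m)\ge U_jf_j\},\qquad W_j=W_j(m_j),
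\]
and let $D_j$ be the duration of $W_j$.

The hypotheses of Lemma~\ref{lem:local} fail with $\bP$-measure at most $C_\rho m^3e^{-\alpha_0m}$. Indeed, except on a smaller event, the horizon is at most $m^2$ within distance $m^5$, and then $W_0(m)$ lasts at most $Cm^3$ by Lemma~\ref{lem:lambda}. By \eqref{eq:tau} and Markov's inequality, more than $R$ collisions occur in a time $t$ with measure at most $C_\rho t/R$. Finally, a given flight has a contact of clearance at most $\delta$ with measure at most $C_\rho\sqrt\delta$. It follows that, for some $\alpha>0$ \emph{depending only on $d$},
\begin{equation}\label{eq:windows}
\bP(D_0>t)\le C_\rho e^{-t^{1/5}},\qquad \bE[\,1+D_0\,;\,m_0\ge m\,]\le C_\rho e^{-\alpha m}.
\end{equation}

For $i\le k\le l$, let $\cN(i,k,l)$ be the event that $W_j\subset(-\infty,l]$ for all $j<k$ and $W_j\subset[i,\infty)$ for all $j\ge k$.

\begin{proposition}\label{prop:markov}
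Fix a typical $\omega$ and the word $A_i\cdots A_l$. Under $\mu$ conditioned on $\cN(i,k,l)$, the \emph{past data} $((A_j)_{j\le l},(m_j)_{j<k})$ and the \emph{future data} $((A_j)_{j\ge i},(m_j)_{j\ge k})$ are independent.
\end{proposition}

\begin{proof}
Describe a trajectory between the collisions $-N$ and $N$ by its word and its endpoints. The density of $\mu$ is $c_{-N}c_Nw=\prod_jf_j^N$, where $f_j^N$ are the symmetric factors above and the two cosines are included in the end factors. Define $f_j^N(m)$ like $f_j(m)$, but truncate the windows at $\pm N$. On a side which reaches $\pm N$, prescribe the endpoint and use the front issued from it; there, certification requires the end segment to leave its ball. For a true path, $f_j^N(m)$ increases and equals $f_j^N$ for large $m$. If a word and two endpoints are not those of a true path, then some flight is never certified. Hence, for \emph{all} words and endpoints, the density of $\mu$ equals
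\[
\sum_{(m_j)}\ \prod_j\big(f_j^N(m_j)-f_j^N(m_j-1)\big).
\]
The summand is the joint density of the word, the endpoints and the variables $m_j^N=\min\{m:f_j^N(m)\ge U_jf_j^N\}$. Each factor depends only on the data in its window. So on the finite-volume version of $\cN(i,k,l)$, this density is a function of the past data and $q_{-N}$ times a function of the future data and $q_N$.

Lemma~\ref{lem:local} holds for truncated windows with the same proof, since $Q=0$ at a prescribed endpoint. So almost surely $f_j^N\to f_j$, and $m_j^N=m_j$ for large $N$. By the Borel--Cantelli lemma, $m_j^N\le C\log|j|$ for all large $|j|$, uniformly in $N$, and these windows last at most $C\log^3|j|$. As $t_j/j$ has a positive limit, they do not meet $[i,l]$. We can therefore let $N\to\infty$.
\end{proof}

We call $k$ a \emph{cut} if $A_{k-5}\cdots A_{k+5}$ alternates between two balls and $\cN(k-5,k,k+5)$ holds. Its \emph{state} is $(A_k,A_{k+1})$. Given a cut at $k$, the earlier cuts are determined by the past data and the later ones by the future data. By Proposition~\ref{prop:markov}, the successive states form a Markov chain. Cuts and their states are invariant under time reversal, so the chain is reversible. This proves Theorem~\ref{thm:cuts}(1).

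\subsection{Existence of cuts}

Let $S=\eps_1/\rho$, and tile $\R^d$ by cubes $\mathsf Q_x$ of side $S$, with $x\in\Z^d$. Let $o=(100d,0,\dots,0)$. The \emph{partners} of $\mathsf Q_x$ are the cubes $\mathsf Q_{x\pm o+y}$ with $|y|\le1$. Two centres \emph{see} each other if no third centre is within distance $3$ of the segment joining them. A centre is \emph{exposed} if it sees at least $9/10$ of the centres of each partner of its cube. The site $x$ is \emph{open} if each of $\mathsf Q_x$ and $\mathsf Q_{x+o}$ contains at least $\rho S^d/2$ centres, at least $9/10$ of which are exposed.

Two given centres in partner cubes fail to see each other with probability at most $C\eps_1$, and $\rho S^d\to\infty$ as $\rho\to0$. By Markov's inequality, a site is open with probability at least $1-C\eps_1$ for small $\rho$. The range of dependence is bounded in terms of $d$. We fix $\eps_1=\eps_1(d)$ small enough for Peierls' argument to apply.

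For each open $x$, choose by a local rule a \emph{gate} $\xi_x$: a pair of exposed centres, in $\mathsf Q_x$ and $\mathsf Q_{x+o}$, which see each other. For neighbouring open sites $x$ and $y$, let $\Gamma(x,y)$ be the measure of the trajectories with a cut in state $\xi_x$ at index $0$ and a cut in state $\xi_y$ at an index between $1$ and $30$.

\begin{lemma}\label{lem:gates}
Let $p\ge1$. If $\rho$ is small enough in terms of $d$ and $p$, then $\mathbb E[\,\Gamma(x,y)^{-p};\ x,y\text{ open}\,]<\infty$.
\end{lemma}

\begin{proof}
The first centres of $\xi_x$ and $\xi_y$ both see some centre in $\mathsf Q_{x+o}$. Through it, join an alternating word in $\xi_x$ to an alternating word in $\xi_y$, each long enough to contain a cut. Prolong this central word on each side by $r$ exposed centres, taken alternately in the two cubes of the corresponding site, each seeing the previous one. There are at least $\rho S^d/3=\eps_1S^{d-1}/3$ choices for each letter.

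In such a word, consecutive directions are nearly opposite. So every string with endpoints on the facing caps is a true path, with incidences at least $1/2$ and flights of length between $S$ and $CS$. After each collision, the curvature of a front lies between $1$ and $5$. Each flight therefore contributes at least $(CS)^{1-d}$ to $w$. By Lemma~\ref{lem:lambda}, $W_j(1)\subset[j-4,j+5]$ when this interval lies in the word. This window certifies the flight, and $f_j(1)\ge f_j/C$. So the trajectories which follow one of these words, with $m_j=1$ for all such $j$, have measure at least $c_\rho e^{-C_5r}$. Here $C_5$ depends only on $d$.

They have the two required cuts, unless the window of some other flight $j$ reaches the central word. By Lemma~\ref{lem:lambda} and the minimality of the blocks, this forces $m_j\ge(r/10)\log S$ when $r\ge80$. A window contains at most $D_j$ flights longer than $1$. By mass transport and \eqref{eq:windows}, the expected measure of these failures is at most $C_\rho S^{-\alpha r/10}$. By Markov's inequality, the probability that $x$ and $y$ are open and $\Gamma(x,y)<\frac12c_\rho e^{-C_5r}$ is at most $C_\rho e^{C_5r}S^{-\alpha r/10}$. It remains to take $S$ large.
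\end{proof}

There are infinite paths of open sites, and their gates are joined by true paths. So cuts have positive measure in $V_\infty$.

\section{Proof of Theorem~\ref{thm:cuts}}\label{sec:tail}

\subsection{Functions of the past and of the future}

Let $n$ be large and $T=(\log n)^6$. Tile $\R^d$ by boxes $\sB$ of side $T$, and write $k\sB$ for the concentric box of side $kT$. A box is \emph{regular} if, in $30\sB$, the configuration satisfies $(\mathrm R_{T^{d+1}})$ and the horizon is at most $\sqrt T$. This has probability tending to $1$. A ball is regular if its centre lies in $10\sB$ for a regular box $\sB$. By Lemma~\ref{lem:R}, there is $K=T^C$ such that a trajectory has at most $K/2$ collisions within time $5T$ of a regular ball. Note that $K^{C\log K}=n^{o(1)}$.

Stop the future word $A_1A_2\cdots$ at the first index $k^+$ at which it splits into two words of length at least $T$. Define $k^-$ in the same way for the past word $A_0A_{-1}\cdots$. Proposition~\ref{prop:sob} applies with these rules to the charts centred in $5\sB$, if $\sB$ is regular.

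Let $F\in[0,1]$ be a translation invariant function of $\omega$, of $(A_j)_{j\ge0}$ and of the cuts in $[1,\infty)$. Denote its shifts by $F_j$. With conditional expectations taken for fixed $\omega$, put
\[
H_j=E[F_j\mid(A_i)_{i\le j}],\qquad g^-=E[F\mid A_{k^-},\dots,A_0],\qquad g^+=E[F_{k^+}\mid A_1,\dots,A_{k^+}].
\]

\begin{lemma}\label{lem:hopf}
For large $n$, the following holds.
\begin{enumerate}
\item If $G\in[0,1]$ is a function of $\omega$, of $(A_j)_{j\le0}$ and of the cuts up to $k^-$, then $|\bE[\,G(F-g^-);\ A_0\text{ regular}\,]|\le n^{-90}$.
\item $|\bE[\,F_{k^+}-g^+;\ 0\text{ is a cut},\ A_1\text{ regular}\,]|\le n^{-90}$.
\item $\bE[\,(g^+-g^-)^2;\ A_0,A_1\text{ regular}\,]\le CK^2\,\bE|F_1-F_0|+Cn^{-90}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition on the stopped past word, and let $\cN=\cN(k^-,k,0)$, where $k$ is the splitting index. If $\cN$ fails, some window lasts at least $T$ and meets $[k^-,0]$. A time interval of length $T$ contains at most $K$ collisions with regular balls. So mass transport and \eqref{eq:windows} give $\bP(\cN^c,\ A_0\text{ regular})\le n^{-100}$.

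On $\cN$, the variable $G$ is a function of the past data and $F$ is a function of the future data. By Proposition~\ref{prop:markov}, their conditional covariance is at most four times the conditional probability of $\cN^c$. This proves (1). The same argument with the stopped future word proves (2). Taking for $G$ the indicator of the set where $H_0>g^-$, and then of its complement, we see that $g^-$ is within $2n^{-90}$ of $H_0$ in $L^1$ on regular balls. In the same way $g^+$ is that close to $H_{k^+}$.

Finally, by stationarity,
\[
\bE(H_1-H_0)^2=2\bE[H_0^2]-2\bE[H_0H_1]=2\bE[H_0(F_0-F_1)]\le2\bE|F_1-F_0|,
\]
and $k^+\le K$ when $A_1$ is regular. This proves (3).
\end{proof}

\subsection{Ergodicity}

\begin{proposition}\label{prop:erg}
The collision map is ergodic for the restriction of $\bP$ to $V_\infty$.
\end{proposition}

\begin{proof}
Let $F\in[0,1]$ be invariant. By Lemma~\ref{lem:lambda} and \eqref{eq:Q}, a typical trajectory is determined by its word. Approximating $F$ by functions of finitely many letters and shifting, we see that $F$ is a function of $\omega$ and $(A_j)_{j\ge0}$. The proof of Lemma~\ref{lem:hopf} shows that $H_j$ does not depend on $j$, so $H_0=F$ by martingale convergence. Hence $g^-\to F$ in measure as $n\to\infty$.

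Fix a chart with rational data, and work on the event that it is far enough from the balls. With probability tending to $1$, its box is regular and $\cE\le n^{-80}$. Proposition~\ref{prop:sob}, with $\eta_*=1/n$, shows that $F$ is almost everywhere constant on the chart. Overlapping charts cover $V\times\mathbb S^{d-1}$, so $F$ is constant on the flights in each component of $V$. Its value on $V_\infty$ is a translation invariant function of $\omega$, hence a constant.
\end{proof}

The product with the Bernoulli shift $(U_j)$ is ergodic as well. So almost every trajectory in $V_\infty$ has infinitely many cuts in both directions.

\subsection{The tail estimate}

\begin{proof}[Proof of Theorem~\ref{thm:cuts}(2)]
A \emph{block} is the part of a trajectory between consecutive cuts. Let $F=1$ if the centres hit from index $0$ to the first positive cut have diameter at least $n$, and $F=0$ otherwise. Write $b=b(n)$. The sequence $F_j$ can increase only at a cut which starts a block of diameter at least $n$. Hence
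\begin{equation}\label{eq:Fb}
\bE|F_1-F_0|\le2b,\qquad \bE[\,F_{k^+};\ 0\text{ is a cut},\ A_1\text{ regular}\,]\le(K+1)b .
\end{equation}
Fix $\eps=10^{-4}$ and $\theta>0$ with $101\theta<2\gamma-1$. Take $\rho$ so small that Lemma~\ref{lem:gates} holds with $p=11/\theta$.

\step{Good boxes}
Call \emph{clusters} the components of the union of the closed balls of radius $20$ around the centres. For small $\rho$ their diameters have exponential tails. The \emph{filling} of a cluster is its union with the bounded components of its complement. For a box $\sB$, let $O$ be the complement of the fillings of the clusters meeting $10\sB$.

Call $\sB$ \emph{good} if it is regular, if these clusters have diameter at most $\sqrt T$, and if there is an open site, with an open neighbour, whose gate segment meets $O\cap\sB$. For small $\rho$, a given site has positive probability of being open, with an open neighbour and a gate segment contained in no filling. By the ergodic theorem, $\sB$ is therefore good with probability tending to $1$. Goodness has a bounded range of dependence.

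In a good box, the maximal fillings are disjoint continua of diameter at most $\sqrt T$ which do not separate $\R^d$. So any two points of $O\cap3\sB$ can be joined in $O\cap4\sB$, by following a segment and going around the fillings. Also, a path of diameter at least $n$ which meets $\sB$ must meet $O\cap3\sB$. We call a flight \emph{central} if it meets $O\cap3\sB$ for some good box $\sB$.

\step{The function $g^-$ is small on most central flights}
Let $\cE_\sB$ be the integral of $(g^+-g^-)^2$ over the flights meeting $5\sB$. Choose a gate as in the definition of a good box. Call the box \emph{exceptional} if $\cE_\sB>n^{-90\theta}$, or if the cuts at this gate have measure less than $n^{-\theta}$, or if the integral of $g^+$ over these cuts exceeds $n^{-2\theta}$. By Lemma~\ref{lem:hopf}, \eqref{eq:Fb} and Lemma~\ref{lem:gates},
\[
\mathbb E[\cE_\sB;\ \sB\text{ good}]\le n^{o(1)}(b+n^{-90}),
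\]
and a box is good and exceptional with probability at most $n^{91\theta}b+n^{-10}$.

Let $\sB$ be good and not exceptional. Apply Proposition~\ref{prop:sob}, with $\eta_*=n^{-20}$ and $t=\eps/K^2$, to the charts of size $1$ centred within distance $2$ of $O\cap4\sB$. In each of them, $g^-$ is within $t$ of its median outside a set of measure at most
\begin{equation}\label{eq:chart}
n^{41\theta}\cE_\sB^\gamma+n^{-9}\le n^{-3\theta}.
\end{equation}
So the medians of two charts with a substantial overlap differ by at most $2t$. Any two of our charts are joined by a chain of at most $K$ such overlaps. On the other hand, $g^-\le\eps/5$ on a set of flights of the gate of measure at least $n^{-\theta}/4$, and this set is covered by a bounded number of charts. Hence one median is at most $\eps/4$, and all are at most $\eps/2$. Summing the left side of \eqref{eq:chart} over charts, and using Jensen's inequality, we get
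\begin{equation}\label{eq:central}
\bP(\text{the flight }0\text{ is central and }g^-\ge\eps)\le n^{100\theta}b^\gamma+n^{-8}.
\end{equation}

\step{Counting long blocks}
Write $g_j^-$ and $k_j^-$ for the shifts of $g^-$ and $k^-$. Call an index $j$ \emph{low} if $A_j$ is regular, if $g_j^-<\eps$, and if the centres hit between $k_j^-$ and the last cut up to $k_j^-$ have diameter at least $n$. We attach $j$ to that cut. Let $G$ be the indicator that $0$ is the first low index attached to its cut. By mass transport $\bE G\le b$. Since $k_j^-$ is non-decreasing in $j$, Lemma~\ref{lem:hopf}(1) applies to $G$, and
\begin{equation}\label{eq:low}
\bE[GF]\le\eps b+n^{-90}.
\end{equation}

Consider a block of diameter at least $8n$. By \eqref{eq:tau} we may discard the blocks containing a flight longer than $n/2$. Let $\mathcal J$ be the interval of the indices $j$ of the block such that $F_j=1$ and the centres hit in the block up to $j$ have diameter at least $2n$. The part of the trajectory indexed by $\mathcal J$ has diameter at least $n$.

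Suppose that $\mathcal J$ contains an index $j$ with $A_j$ regular and $g_j^-<\eps$. Then $j$ is low and is attached to the first cut of the block. The first such low index satisfies $G=F=1$. The measure of these blocks is therefore bounded by \eqref{eq:low}.

In the remaining blocks, $g^-\ge\eps$ on all the central flights of $\mathcal J$. By Peierls' argument, outside an event of measure $C_\rho e^{-n/(CT)}$, every path of diameter at least $n$ issued from $A_0$ meets at least $n/(CT)$ good boxes. We apply this at the first index of $\mathcal J$. A central flight is shorter than $\sqrt T$, so $\mathcal J$ contains at least $n/(CT)$ central flights. By mass transport and \eqref{eq:central}, we conclude that for large $n$
\[
b(8n)\le\eps\,b(n)+n^{-1+101\theta}\,b(n)^\gamma+n^{-7}.
\]
By our choice of $\theta$, there is $\beta\in(2,3)$ with $(1-\gamma)\beta<1-101\theta$. Moreover $8^\beta\eps<1/2$. So for large $n$ and any $a\ge1$, the bound $b(n)\le an^{-\beta}$ implies $b(8n)\le a(8n)^{-\beta}$. As $b$ is bounded and non-increasing, the theorem follows.
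\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:end}

We use the following theorem of De Masi, Ferrari, Goldstein and Wick \cite{DFGW}. Let $(\zeta_k)$ be a stationary, ergodic and reversible Markov chain, and let $Y(\zeta_0,\zeta_1)\in\R^d$ be square integrable and antisymmetric. Then the diffusively rescaled sums of the $Y(\zeta_k,\zeta_{k+1})$ converge in distribution to a Brownian motion, in probability with respect to $\zeta_0$. The variance of its first coordinate is
\[
\inf_{f\text{ bounded}}\mathcal D(f),\qquad \mathcal D(f)=E\big[(Y_1+f(\zeta_1)-f(\zeta_0))^2\big].
\]

\step{Convergence}
Let $\zeta_k$ be the configuration seen from the state of the $k$-th cut, under $\bP$ conditioned on having a cut at $0$ in $V_\infty$. By Theorem~\ref{thm:cuts} and Proposition~\ref{prop:erg}, this chain is stationary, reversible and ergodic. The displacement of the centre $A_k$ between two cuts is an antisymmetric function of $(\zeta_0,\zeta_1)$, because $\omega$ has no translation symmetry. It is square integrable since $\beta>2$. So the theorem applies.

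By Kac's formula and the ergodic theorem, the time of the $k$-th cut is almost surely equivalent to $\bar tk$, for a constant $\bar t\in(0,\infty)$. Since the diameters of the blocks are square integrable, the largest of the first $k$ is almost surely $o(\sqrt k)$. Thus every sequence $t\to\infty$ has a subsequence along which the FCLT holds, with a deterministic covariance, for almost every $\omega$ and every initial state in $V_\infty$.

Fix such an $\omega$. Up to a time shift which does not affect the limit, $\nu_\omega$ is an absolutely continuous measure on flights. It is a limit in total variation of measures whose density depends on finitely many letters $A_{-N},\dots,A_N$. For these, apply Proposition~\ref{prop:markov} at the first cut after $N$. This gives the FCLT under $\nu_\omega$ along the subsequence, and hence the convergence in probability.

Now take $\nu_\omega$ uniform on $(V_\infty\cap[0,1]^d)\times\mathbb S^{d-1}$, and average over $\omega$ with weight $|V_\infty\cap[0,1]^d|$. By stationarity, this gives the convergence in Corollary~\ref{cor:annealed}. The law considered there is invariant under rotations, so the covariance is $\sigma^2I$, with $\sigma<\infty$.

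\step{Positivity of the variance}
Let $f$ be bounded. For an open site $x$ whose gate lies in $V_\infty$, let $\Psi(x)$ be the first coordinate of the first centre of $\xi_x$, plus the value of $f$ in the state $\xi_x$. The event defining $\Gamma(x,y)$ involves at most $30$ blocks. By the Cauchy--Schwarz inequality, for neighbours $x$ and $y$,
\[
\mathbb E\big[\,\Gamma(x,y)\,(\Psi(x)-\Psi(y))^2;\ x,y\text{ open, with gates in }V_\infty\big]\le C_\rho\,\mathcal D(f).
\]
Consider a cube of $N^d$ sites, with $N$ large. By Peierls' argument and Menger's theorem in each planar layer, with probability at least $1/2$ it contains $N^{d-1}/C$ disjoint open crossings in the first direction. We may also require their gates to lie in $V_\infty$, since the bounded components of $V$ lie in fillings of clusters, whose diameters have exponential tails. Along each crossing, $\Psi$ changes by at least $NS/2$. Sum over the edges of the crossings, use the Cauchy--Schwarz inequality, and take expectations. With Lemma~\ref{lem:gates}, we obtain
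\[
c_\rho N^d\le\Big(\mathbb E\sum\Gamma(x,y)(\Psi(x)-\Psi(y))^2\Big)^{1/2}\Big(\mathbb E\sum\Gamma(x,y)^{-1}\Big)^{1/2}\le C_\rho N^d\,\mathcal D(f)^{1/2}.
\]
So $\inf_f\mathcal D(f)>0$, and $\sigma>0$. This proves Theorem~\ref{thm:main} and Corollary~\ref{cor:annealed}.\qed

\begin{remark}[What is not proved]
The FCLT is expected for every intensity below the percolation threshold of $V$. Sections~\ref{sec:double} and~\ref{sec:sobolev} and Proposition~\ref{prop:markov} do not use the smallness of $\rho$, but Lemma~\ref{lem:gates} and the good boxes do. Also, the convergence in Theorem~\ref{thm:main} is in probability with respect to $\omega$; we do not prove it for almost every $\omega$.
\end{remark}

\end{document}
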